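\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\ep}{\epsilon}
\newcommand{\mc}{\mathcal}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Lower Bounds for $\ell_p$ Vertex and Subspace Sparsification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the values of $p$ for which minimum $\ell_p$-norm flows have small vertex sparsifiers. For $p=1$ and $p=2$, it is known that the flow costs among $k$ terminals are preserved within a factor of $1+\ep$ by a minor of size $\mathrm{poly}(k,1/\ep)$. We show that these are the only two cases. For every other $p\in[1,\infty]$, a sparsifier may need $2^{\Omega(\min\{k,\ep^{-c}\})}$ vertices, where $c>0$ depends on $p$. The sparsifier can be any graph, and the same bound holds for the number of bits in any data structure.

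For a $d$-dimensional subspace of demands, the setting of Li and Schild (FOCS 2018), only $p=2$ remains. For every other $p$, a data structure with constant distortion needs $\exp(d^{\Omega(1/\log\log d)})$ bits. It follows that subspaces of quotients of $\ell_p$, unlike subspaces or quotients alone, admit no polynomial or quasipolynomial dimension reduction. For $1<p<2$, we also show that the best distortion of a graph of polynomial size is $d^{1/p-1/2}$, up to a factor of $O(\log d)$.

The main ingredients are low-rank matrices that approximate the identity in an $\ell_p$ factorization norm, and a construction that turns any such factorization into flows and potentials on a graph.
\end{abstract}

\pagebreak

\section{Introduction}

A vertex sparsifier replaces a large graph by a small one in which a chosen family of demands costs about as much to route. Shortest paths, electrical flows and maximum flows measure this cost in three different norms, and very different results are known for them. In this work, we treat all $\ell_p$ norms together.

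Fix $p\in[1,\infty]$. For a graph $G$ with edge weights $w_e>0$ and a demand $b\in\R^{V(G)}$ with entries summing to zero, let
$$\|b\|_G:=\min\left\{\left\|(f_e/w_e)_{e\in E(G)}\right\|_p : \text{$f$ is a flow that routes $b$}\right\}.$$
This is the transshipment cost for $p=1$, the square root of the electrical energy for $p=2$, and the congestion for $p=\infty$.

\begin{definition}[$\ell_p$ subspace sparsifiers]\label{def:sparsifier}
Let $\mc S$ be a linear space of demands on $G$ and let $K\ge1$. A weighted graph $H$ is an \emph{$(\mc S,K)$-sparsifier} for $G$ if there is a linear map $P$ from $\mc S$ to the demands on $H$ such that
$$\|b\|_G\le\|Pb\|_H\le K\|b\|_G\qquad\text{for all }b\in\mc S.$$
We call $K$ the \emph{distortion}. For a set of terminals $T$, we write $\mc S_T$ for the space of all demands supported on $T$.
\end{definition}

The usual definitions also require $H$ to contain the terminals, or to be a minor of $G$. Our lower bounds hold without these requirements. Two of them hold even for a \emph{$K$-sketch}, which is any bit string from which a fixed decoder can compute a number in $[\|b\|_G,K\|b\|_G]$ for each query $b\in\mc S$. A query is given by its coefficients with respect to a spanning list $b_1,\dots,b_d$ of $\mc S$, or by its entries when $\mc S=\mc S_T$.

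Li and Schild \cite{LS18} showed that for $p=2$, every $d$-dimensional $\mc S$ has an $(\mc S,1+\ep)$-sparsifier that is a reweighted minor with $O(d\log d/\ep^2)$ edges. They viewed the case $\mc S=\mc S_T$ as an $\ell_2$ version of Steiner point removal. For $p=1$ and $|T|=k$, the cost of a demand in $\mc S_T$ depends only on the distances between terminals, and a minor with $O(k^4)$ vertices preserves these exactly \cite{KNZ14}.

For $p=\infty$, \cite{LS18} records as open the existence of $(1+\ep)$-flow sparsifiers of size $\mathrm{poly}(k,1/\ep)$; see also \cite{AGK14}. Strong lower bounds have been published for exact sparsifiers \cite{KR13,KR14,KM23} and for sparsifiers obtained by contraction \cite{CT24,CTY26}. For the remaining values of $p$, the closest work is that of Kalman and Krauthgamer \cite{KK21}. They sparsify the edge set using Lewis weights, and they show that no local rule eliminates a vertex of degree three exactly when $p\notin\{1,2,\infty\}$. This leaves room for approximate sparsifiers and for global constructions. We know of no earlier superpolynomial lower bound for any $p\in(1,\infty)$.

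There was a reason to expect small sparsifiers. For $p<\infty$, every $d$-dimensional subspace of $\ell_p$ embeds into $\ell_p^m$ with distortion $1+\ep$ for some $m=\mathrm{poly}(d,1/\ep)$ \cite{BLM89,CP15}, and has a sketch of polynomial size \cite{LWW21}. By duality, the same dimension reduction holds for quotients of $\ell_p$ when $1<p<\infty$. The norm $\|\cdot\|_G$ on $\mc S$ uses each operation once: it is a subspace of the quotient of $\ell_p^{E(G)}$ by the circulations.

\subsection{Our Results}

Throughout the paper, $p$ is fixed and all constants may depend on it. Our first theorem concerns terminals.

\begin{theorem}\label{thm:terminal}
Let $p\in(1,\infty]$ with $p\ne2$. There is a $c>0$ such that, for all sufficiently large $k$ and sufficiently small $\ep>0$, there is a graph $G$ with a set $T$ of $k$ terminals for which every $(\mc S_T,1+\ep)$-sparsifier has at least
$$2^{c\min\{k,\ep^{-c}\}}$$
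vertices. Every $(1+\ep)$-sketching scheme uses at least this many bits on some graph with $k$ terminals.
\end{theorem}

The bound is $2^{\Omega(k)}$ for some $\ep=1/\mathrm{poly}(k)$, and it is already superpolynomial for some $\ep=1/\mathrm{polylog}(k)$. For comparison, an arbitrary norm on $\R^k$ is determined within $1+\ep$ by $(1/\ep)^{O(k)}$ real numbers. Cut sparsifiers and multicommodity flow sparsifiers both preserve $\|\cdot\|_G$ on $\mc S_T$ for $p=\infty$, by the max-flow min-cut theorem and by path decomposition respectively. So the endpoint $p=\infty$ also rules out size $\mathrm{poly}(k,1/\ep)$ for them.

For general subspaces, small sparsifiers cannot even achieve constant distortion.

\begin{theorem}\label{thm:sketch}
Let $p\in[1,\infty]$ with $p\ne2$. There is a $c>0$ such that the following hold for all sufficiently large $d$ and all $K\in[2,d^c]$, where $D:=d^{c/\log(K\log d)}$.
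\begin{itemize}
\item (Sketches) Every $K$-sketching scheme uses at least $d^D$ bits on some graph with $d$ spanning demands.
\item (Dimension) There is a graph $G$ and a space $\mc S$ of dimension at most $d$ such that $(\mc S,\|\cdot\|_G)$ has no linear embedding of distortion $K$ into a quotient of $\ell_p^m$ for any $m<d^D$. In particular, every $(\mc S,K)$-sparsifier has at least $d^D$ edges.
\end{itemize}
\end{theorem}

For constant $K$, the bound is $\exp(d^{\Omega(1/\log\log d)})$. For sketches of polynomial size, it forces $K\ge d^{\Omega(1)}$. The theorem can also be read without graphs. The function $x\mapsto\|Ax\|_p$ on $\R^d$ has a sketch of polynomial size for every finite $p$, but the regression value $x\mapsto\min_y\|Ax-By\|_p$ has none in general unless $p=2$.

When the sparsifier is a graph, we get explicit exponents, and these are sharp for $p<2$.

\begin{theorem}\label{thm:graph}
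Let $\alpha:=\frac1p-\frac12$ if $1<p<2$ and $\alpha:=\frac14(\frac12-\frac1p)$ if $2<p<\infty$. For every $d$, there is a graph $G$ and a $d$-dimensional space $\mc S$ such that every $(\mc S,K)$-sparsifier has $\exp(\Omega(d^\alpha/K))$ vertices. Conversely, if $1<p<2$, every $d$-dimensional space of demands on every graph has a sparsifier with $2d$ edges and distortion $O(d^\alpha)$.
\end{theorem}

Together with \cite{KNZ14,LS18}, Theorems \ref{thm:terminal} and \ref{thm:sketch} give a complete classification.

\begin{corollary}
Let $p\in[1,\infty]$.
\begin{itemize}
\item All graphs have $(\mc S_T,1+\ep)$-sparsifiers of size $\mathrm{poly}(|T|,1/\ep)$ if and only if $p\in\{1,2\}$.
\item All graphs have $(\mc S,O(1))$-sparsifiers of size $\mathrm{poly}(\dim\mc S)$ if and only if $p=2$.
\end{itemize}
Both statements remain true if the sparsifier must be a reweighted minor.
\end{corollary}

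We do not settle the size of terminal sparsifiers when $\ep$ is a fixed constant, and we do not claim that the exponent $\alpha$ is optimal for $p>2$.

\subsection{Technical Overview}

To prove Theorems \ref{thm:terminal} and \ref{thm:sketch}, we find a large set $X$ of queries whose costs can be set independently. For every proper subset $A\subset X$, we build a graph in which the queries in $A$ are cheap and the others are expensive. Counting the graphs then gives the lower bound. Pisier \cite{Pis15} uses the same scheme to count general normed spaces. There, nearly orthogonal queries suffice. Here they cannot suffice, since the conclusion is false for $p=2$.

The right condition comes from duality. A query $x$ is cheap if it has a flow $f_x$ of small $\ell_p$ norm. A query $y$ is expensive if it has a potential whose gradient $g_y$ has small norm in the dual space $\ell_{p'}$. Summation by parts shows that $\ip{f_x}{g_y}$ depends on $x$ only through its demand, so these inner products are entries of a matrix $\Phi$ of rank at most $d$. No query is both cheap and expensive, so the diagonal is exempt. We therefore look for a low-rank matrix $\Phi$ with unit diagonal for which
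$$\Phi(x,y)=\ip{f_x}{g_y}\quad\text{for }x\ne y,\qquad\|f_x\|_p\le1,\qquad\|g_y\|_{p'}\le\sigma<1.$$
We call this a \emph{fingerprint}, since our examples are randomized equality tests.

We construct two fingerprints. The first compares a random coordinate of two $n$-bit strings. Its analysis rests on a Taylor expansion on four points, whose leading term is a multiple of $(p-2)^2$. Applying this along a binary tree gives $\sigma=1-1/\mathrm{poly}(n)$. The second repeatedly shortens a string over $\F_q$ by a constant factor. Each round uses $O(\log q)$ random bits and adds only $O(1/q)$ to $\sigma$.

Both constructions draw on work on the approximation property of Banach spaces. Davie \cite{Dav73} compared averages of characters through the $\ell_p$ norm of their difference. Bourgain \cite{Bou92} used multipliers on the Cantor group to show that the uniform approximation function of $L_p$ is not polynomial. The four-point calculation is a quantitative instance of And\^o's theorem on contractive projections \cite{And66}.

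It remains to make $f_x$ and $g_y$ into actual flows and gradients. We place the vertices in a Euclidean space with one coordinate for each expensive query, and use the coordinate functions as potentials. Each coordinate of the factorization becomes a direction for edges. The vertex set is spread out enough that the errors in flow conservation are cheap to repair. This is a dual form of the smoothing used in \cite{JL84} to linearize a Lipschitz extension. We then stretch the vertex set into a $d$-dimensional box, so that all demands lie on its $2d$ faces. Attaching one terminal to each face loses only a polynomial factor in the gap.

Theorem \ref{thm:graph} uses the same construction in a different way. Large graphs realize every quotient of $\ell_p$ up to a constant factor. By oblivious routing, an $n$-vertex graph only realizes norms that are within $O(\log n)$ of a subspace of $\ell_p$. Classical examples separate these two classes of norms by a polynomial factor.

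\section{Preliminaries}

\subsection{Flows and potentials}

Let $p'$ satisfy $1/p+1/p'=1$, with $1/\infty=0$. Graphs are finite, undirected and connected. Connectivity costs no generality, since components can be glued together at a single vertex. Parallel edges are allowed. Replacing them with one edge, whose weight is the $\ell_{p'}$ norm of their weights, does not change $\|\cdot\|_G$.

Orient the edges arbitrarily. A flow $f$ \emph{routes} $b$ if its net inflow at each vertex $v$ is $b(v)$, and its \emph{cost} is $\|(f_e/w_e)_e\|_p$. The \emph{energy} of a potential $\phi\in\R^{V(G)}$ is
$$\mc E_G(\phi):=\left\|\big(w_e(\phi(v)-\phi(u))\big)_{e=(u,v)}\right\|_{p'}.$$
If $f$ routes $b$, then $\ip b\phi=\sum_{e=(u,v)}f_e(\phi(v)-\phi(u))$. So H\"older's inequality gives
\begin{equation}\label{eq:dual}
\ip b\phi\le\|b\|_G\,\mc E_G(\phi).
\end{equation}

\subsection{Factorization norms}

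For a finite set $X$ and a matrix $M\in\R^{X\times X}$, let
$$\gamma(M):=\inf\left\{\max_x\|f_x\|_p\cdot\max_y\|g_y\|_{p'} : M(x,y)=\ip{f_x}{g_y}\text{ for all }x,y\right\},$$
where the vectors may have any finite dimension. When $X$ is a vector space over $\F_2$, we identify a function $h:X\to\R$ with the matrix $h(x+y)$. The indicator function $\delta$ of $0$ is then the identity matrix.

\begin{fact}\label{fact:gamma}
The function $\gamma$ has the following properties.
\begin{itemize}
\item (Norm) $\gamma$ is absolutely homogeneous and subadditive.
\item (Pullback) $\gamma(h\circ\pi)\le\gamma(h)$ for every $\F_2$-linear map $\pi$.
\item (Characters) $\gamma(\chi)\le1$ for every character $\chi:X\to\{\pm1\}$.
\item (Entries) $\gamma(h)\le\min\{\|h\|_p,\|h\|_{p'}\}$, where $h$ is viewed as a vector in $\R^X$.
\end{itemize}
\end{fact}

\begin{proof}
A factorization of value $a$ can be scaled so that $\|f_x\|_p\le a^{1/p}$ and $\|g_y\|_{p'}\le a^{1/p'}$. Concatenating two such factorizations proves subadditivity. For ``Pullback,'' use $f_{\pi x}$ and $g_{\pi y}$. For ``Characters,'' use $\chi(x+y)=\chi(x)\chi(y)$. For ``Entries,'' let one of the two families be the standard basis.
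\end{proof}

\subsection{Counting norms}

Call a seminorm on $\R^d$ \emph{$m$-representable} if it has the form $a\mapsto\min_{z\in Z}\|La-z\|_p$ for a linear map $L:\R^d\to\R^m$ and a subspace $Z\subseteq\R^m$. If $H$ has at most $m$ edges and $P$ is linear, then $a\mapsto\|Pa\|_H$ is $m$-representable, with $Z$ the space of circulations divided by the weights. For an $n$-vertex graph we may take $m=n^2$.

\begin{lemma}\label{lem:count}
Let $(a_x)_{x\in X}$ be a finite family in $\R^d$ and let $\beta\in(0,1]$. Suppose that for every proper subset $A\subset X$, some $m$-representable seminorm is at most $1$ on $a_x$ for all $x\in A$, and at least $1+\beta$ on $a_y$ for all $y\notin A$. Then
$$|X|\le O\left((m+d)^2\log\frac{m+d}{\beta}\right).$$
\end{lemma}

The proof is a rounding argument, given in Appendix \ref{app:count}.

\section{Realizing factorizations by graphs}

In this section, we build the graphs used in all three lower bounds. For $\xi\in\R^Y$, write $\phi_\xi(z):=\ip\xi z$.

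\begin{lemma}\label{lem:realize}
Let $Y$ be a nonempty finite set, let $v_1,\dots,v_d,h_1,\dots,h_M\in\R^Y$, and let $\kappa>0$. There is a graph $G$ with $V(G)\subset\R^Y$, and there are probability vectors $\rho_i^+,\rho_i^-$ on $V(G)$ for $i\in[d]$, such that the demands $b_i:=\rho_i^+-\rho_i^-$ satisfy the following.
\begin{itemize}
\item (Flows) If $\sum_ia_iv_i=\sum_jf_jh_j$, then $\|\sum_ia_ib_i\|_G\le\|f\|_p+\kappa(\|a\|_1+\|f\|_1)$.
\item (Potentials) $\mc E_G(\phi_\xi)\le\|(\ip\xi{h_j})_j\|_{p'}+\kappa\|\xi\|_1$ for all $\xi\in\R^Y$.
\item (Drops) $\ip{b_i}{\phi_\xi}=\ip\xi{v_i}$ for all $i$ and $\xi$.
\item (Support) Every $z$ in the support of some $\rho_i^\pm$ has $\|z\|_\infty\le1+\sum_l\|v_l\|_\infty$.
\end{itemize}
\end{lemma}

We measure distances in $\R^Y$ in the $\ell_\infty$ norm. The \emph{transport cost} of a signed measure $\theta$ of total mass zero is the supremum of $\int u\,d\theta$ over 1-Lipschitz functions $u$. Convolution with a probability measure does not increase it. For a measure $\rho$, let $\partial_h\rho$ be the translate of $\rho$ by $h$, minus $\rho$.

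We need two propositions. The first says that $\partial_h\rho$ is nearly linear in $h$ when $\rho$ is spread out. Call $(a,f)$ a \emph{relation} if $\sum_ia_iv_i=\sum_jf_jh_j$, and define its \emph{defect} to be
$$\theta_\rho(a,f):=\sum_ia_i\,\partial_{v_i}\rho-\sum_jf_j\,\partial_{h_j}\rho.$$

\begin{proposition}\label{prop:defect}
For any finite list of relations and any $\tau>0$, there is a finitely supported probability measure $\rho_0$ for which each of their defects has transport cost at most $\tau^2$.
\end{proposition}

\begin{proof}
Let $g$ be a standard Gaussian vector in $\R^Y$, let $u$ be 1-Lipschitz, and put $U(h):=\E\,u(Rg+h)$. Gaussian integration by parts gives
$$\frac{\partial^2U}{\partial h_y\partial h_{y'}}(h)=\frac1R\,\E\left[g_{y'}\frac{\partial u}{\partial z_y}(Rg+h)\right],$$
which is at most $1/R$ in absolute value. Hence $|U(h)-U(0)-\ip{\nabla U(0)}h|\le\|h\|_1^2/R$. If $\rho$ is the law of $Rg$, then $\int u\,d(\partial_h\rho)=U(h)-U(0)$. The linear terms cancel in a relation, so each defect has transport cost $O(1/R)$, with a constant depending only on the vectors and the list.

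Now replace $\rho$ by a finitely supported probability measure within transport cost $1/R$ of it. This changes each defect by transport cost $O(1/R)$. Taking $R$ large completes the proof.
\end{proof}

The second proposition says that small defects can be repaired at little cost to either flows or potentials.

\begin{proposition}\label{prop:repair}
Let $\theta$ be finitely supported, with transport cost at most $\tau^2$. There is a set of weighted edges on its support on which $\theta$ can be routed at cost at most $\tau$, and on which every 1-Lipschitz potential has energy at most $\tau$.
\end{proposition}

\begin{proof}
By linear programming duality, $\theta$ is routed by moving masses $m_e>0$ between pairs of points at distances $l_e>0$, with $\sum_em_el_e\le\tau^2$. Join each such pair by an edge of weight $w_e:=m_e^{1/p'}l_e^{-1/p}\tau^{2/p-1}$. Then
$$m_e/w_e=(m_el_e)^{1/p}\tau^{1-2/p}\qquad\text{and}\qquad w_el_e=(m_el_e)^{1/p'}\tau^{1-2/p'}.$$
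The first vector has $\ell_p$ norm at most $\tau$, and the second has $\ell_{p'}$ norm at most $\tau$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:realize}]
Fix a basis of the linear space of relations, of size $s$ say. There is a $C_0$ such that the coefficients of any relation $(a,f)$ in this basis have $\ell_1$ norm at most $C_0(\|a\|_1+\|f\|_1)$. Let $\tau:=\kappa/(C_0+s+1)$, and apply Proposition \ref{prop:defect} to the basis to obtain $\rho_0$.

\textbf{Demands.} Choose a positive integer $n$ that is at least the norm of every point in the support of $\rho_0$. Let $\nu_i$ be the law of $jv_i$ for uniform $j\in\{0,\dots,n-1\}$, and set $\rho:=\rho_0*\nu_1*\dots*\nu_d$. The defects of the basis with respect to $\rho$ still have transport cost at most $\tau^2$. Let $\rho_i^-$ be the same convolution with $\nu_i$ omitted, and let $\rho_i^+$ be the translate of $\rho_i^-$ by $nv_i$. By telescoping,
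$$\partial_{v_i}\rho=(\rho_i^+-\rho_i^-)/n=b_i/n.$$

\textbf{Edges.} We first build a graph $G'$. For each $z$ in the support of $\rho$ and each $j$ with $h_j\ne0$, add a \emph{main edge} from $z$ to $z+h_j$ of weight $\rho(z)^{1/p'}$. For each basis relation, add the edges that Proposition \ref{prop:repair} gives for its defect. Include the supports of all $\rho_i^\pm$ in the vertex set. Finally, make the graph connected using edges so light that every 1-Lipschitz potential has energy at most $\tau$ on them.

\textbf{Flows.} Given a relation $(a,f)$, send $f_j\rho(z)$ units along the main edge from $z$ to $z+h_j$. The ratio of flow to weight on this edge is $f_j\rho(z)^{1/p}$, so the cost is at most $\|f\|_p$. This flow routes $\sum_jf_j\partial_{h_j}\rho$. Since defects are linear in the relation, $\theta_\rho(a,f)$ can be routed on the repair edges at cost at most $C_0\tau(\|a\|_1+\|f\|_1)$. The sum of the two flows routes $\frac1n\sum_ia_ib_i$.

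\textbf{Potentials.} The energy of $\phi_\xi$ on the main edges is $\|(\ip\xi{h_j})_j\|_{p'}$. Since $\phi_\xi$ is $\|\xi\|_1$-Lipschitz, the other edges add at most $(s+1)\tau\|\xi\|_1$.

\textbf{Rescaling.} Obtain $G$ from $G'$ by dividing all vertex positions by $n$ and multiplying all weights by $n$. This divides flow costs by $n$ and preserves the energies of the $\phi_\xi$, which proves the first two guarantees. In $G$, the measure $\rho_i^+$ is the translate of $\rho_i^-$ by $v_i$, which proves ``Drops.'' ``Support'' follows from the choice of $n$.
\end{proof}

\subsection{From fingerprints to graphs}

\begin{definition}[Fingerprints]
A \emph{$(d,\sigma)$-fingerprint} on a finite set $X$ consists of functions $\chi_1,\dots,\chi_d:X\to\{\pm1\}$ and positive weights $\mu_1,\dots,\mu_d$ with sum $1$, such that the matrix $\Phi(x,y):=\sum_i\mu_i\chi_i(x)\chi_i(y)$ satisfies $\gamma(\Phi-\eta I)\le\sigma$ for some $\eta\in\R$.
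\end{definition}

Functions may be repeated, so $d$ can always be increased.

\begin{lemma}\label{lem:shatter}
Suppose that $X$ has a $(d,\sigma)$-fingerprint, and let $\sigma'>\sigma$. For every proper subset $A\subset X$, there is a graph $G_A$ with probability vectors $\rho_i^\pm$ such that the demands $b_i:=\rho_i^+-\rho_i^-$ and $b^x:=\sum_i\mu_i\chi_i(x)b_i$ satisfy the following.
\begin{itemize}
\item (Cheap queries) $\|b^x\|_{G_A}\le1$ for all $x\in A$.
\item (Expensive queries) For all $y\notin A$, there is a potential $\phi_y$ of energy at most $\sigma'$ such that $\ip{b_i}{\phi_y}=\chi_i(y)$ for all $i$, and $|\phi_y|\le d+1$ on the supports of the $\rho_i^\pm$. In particular, $\|b^y\|_{G_A}\ge1/\sigma'$.
\end{itemize}
\end{lemma}

\begin{proof}
Pick $\sigma''\in(\sigma,\sigma')$ and a factorization of $\Phi-\eta I$ with $\|f_x\|_p\le1$ and $\|g_y\|_{p'}\le\sigma''$. Apply Lemma \ref{lem:realize} with
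$$Y:=X\setminus A,\qquad v_i:=(\chi_i(y))_{y\in Y},\qquad h_j:=(g_y(j))_{y\in Y}.$$
Let $x\in A$. Every $y\in Y$ differs from $x$, so $\Phi(x,y)=\ip{f_x}{g_y}$. Equivalently,
$$\sum_i\mu_i\chi_i(x)v_i=\sum_jf_x(j)h_j.$$
By ``Flows,'' $b^x$ has cost at most $1+\kappa(1+\|f_x\|_1)$. For $y\in Y$, let $\phi_y(z):=z_y$. By ``Potentials,'' its energy is at most $\sigma''+\kappa$. For small enough $\kappa$, multiplying all weights by a number slightly larger than $1$ turns these bounds into $1$ and $\sigma'$. The other properties of $\phi_y$ are ``Drops'' and ``Support.'' The last claim follows from (\ref{eq:dual}), as $\ip{b^y}{\phi_y}=\sum_i\mu_i=1$.
\end{proof}

\section{Lower bound for terminals}

In this section, we prove Theorem \ref{thm:terminal}. We construct a short fingerprint with $\sigma$ slightly below $1$, and then attach terminals to the resulting graphs.

\subsection{A fingerprint of linear length}

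\begin{lemma}\label{lem:hamming}
Let $p\ne2$. There is an $\eta\in(0,1)$ such that for every $n=2^t$, the set $\F_2^n$ has an $(n+1,1-\eta^t)$-fingerprint.
\end{lemma}

The assumption $p\ne2$ enters only through the next proposition. Let $s_1,s_2:\F_2^2\to\{\pm1\}$ be the two coordinate characters.

\begin{proposition}\label{prop:four}
Let $p\ne2$. There is an $\eta\in(0,1)$ with
$$\gamma\left(\frac{1+s_1+s_2}3-\eta s_1s_2\right)\le1-\eta.$$
\end{proposition}

\begin{proof}
If $p\in\{1,\infty\}$, take $\eta=1/3$. The function then takes the values $\pm2/3$, and the ``Entries'' property applies.

Now let $1<p<\infty$. For small $\tau>0$, define positive functions
$$f:=1+\tau(s_1+s_2)+\frac{2-p}2\,\tau^2s_1s_2\qquad\text{and}\qquad g:=f^{p-1}.$$
Let $h(\Delta):=\E_z[f(z)g(z+\Delta)]$. Since $h(x+y)=\E_z[f(z+x)g(z+y)]$,
$$\gamma(h)\le(\E f^p)^{1/p}(\E g^{p'})^{1/p'}=\E f^p=h(0).$$
By Taylor expansion, the Fourier coefficient of $s_1s_2$ in $g$ is
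$$(p-1)\frac{2-p}2\,\tau^2+(p-1)(p-2)\tau^2+O(\tau^3)=\frac{(p-1)(p-2)}2\,\tau^2+O(\tau^3).$$
The coefficient of $s_1s_2$ in $h$ is therefore $-\frac14(p-1)(p-2)^2\tau^4+O(\tau^5)$. Fix $\tau$ small enough that this is negative, and write $h=c_0+c_1s_1+c_2s_2-as_1s_2$ with $a>0$.

Let $c:=\max\{c_0,c_1,c_2\}$. Adding a nonnegative multiple of a character to $h$ preserves the inequality $\gamma(h)\le h(0)$. Hence
$$\gamma\big(c(1+s_1+s_2)-as_1s_2\big)\le3c-a.$$
Since $3c-a\ge\E f^p>0$, we can divide by $3c$ and take $\eta:=a/(3c)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:hamming}]
Define $\Phi_t$ on $\F_2^{2^t}$ by $\Phi_0(\Delta):=(1+(-1)^\Delta)/2$ and
$$\Phi_t(\Delta_1,\Delta_2):=\frac{1+\Phi_{t-1}(\Delta_1)+\Phi_{t-1}(\Delta_2)}3,$$
where $\Delta_1$ and $\Delta_2$ are the two halves of the string. Then $\Phi_t$ is a convex combination, with positive weights, of the constant character and the $n$ coordinate characters. We show by induction that $R_t:=\Phi_t-\eta^t\delta$ has $\gamma(R_t)\le1-\eta^t$. For the base case, $R_0=0$.

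Pull back the function in Proposition \ref{prop:four} along $(\Delta_1,\Delta_2)\mapsto(\ip{u_1}{\Delta_1},\ip{u_2}{\Delta_2})$, and average over independent uniform vectors $u_1$ and $u_2$. This turns $s_i$ into $\delta(\Delta_i)$ and $s_1s_2$ into $\delta(\Delta_1,\Delta_2)$. By Fact \ref{fact:gamma}, the function
$$J:=\frac{1+\delta(\Delta_1)+\delta(\Delta_2)}3-\eta\,\delta(\Delta_1,\Delta_2)$$
has $\gamma(J)\le1-\eta$. Moreover,
$$R_t=\eta^{t-1}J+\frac{(1-\eta^{t-1})+R_{t-1}(\Delta_1)+R_{t-1}(\Delta_2)}3.$$
Therefore $\gamma(R_t)\le\eta^{t-1}(1-\eta)+(1-\eta^{t-1})=1-\eta^t$.
\end{proof}

\subsection{Attaching terminals and proof of Theorem \ref{thm:terminal}}

We join one terminal to the support of each $\rho_i^\pm$. The new edges are light enough that a near-optimal flow must split among them in nearly the proportions $\rho_i^\pm$.

\begin{proposition}\label{prop:terminals}
Let $p>1$, and suppose that $X$ has a $(d,1-2\zeta)$-fingerprint with $0<\zeta\le1/2$. There are numbers $U>0$ and $\beta=\Theta(\zeta^2/d^2)$, with $\beta\le1$, and demands $(a_x)_{x\in X}$ on a set of $2d$ terminals with the following property. For every proper subset $A\subset X$, some graph $\widehat G_A$ containing these terminals has
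$$\|a_x\|_{\widehat G_A}\le U\quad\text{for }x\in A,\qquad\|a_y\|_{\widehat G_A}\ge(1+\beta)U\quad\text{for }y\notin A.$$
\end{proposition}

\begin{proof}
Write $r:=p'$, which is finite. Choose $C\ge1$ such that $(1-u)^r\le1-ru+Cu^2$ whenever $|u|\le1/2$, and let
$$\lambda:=\frac\zeta{4C(d+1)^2}.$$
Take $G_A$ from Lemma \ref{lem:shatter} with $\sigma'=1-\zeta$. To form $\widehat G_A$, add terminals $t_i^+$ and $t_i^-$ for $i\in[d]$. Join $t_i^\pm$ to each $z$ in the support of $\rho_i^\pm$ by an edge of weight $\lambda^{1/p}(\mu_i\rho_i^\pm(z))^{1/r}$. Define $a_x(t_i^\pm):=\pm\mu_i\chi_i(x)$.

\textbf{Cheap queries.} Let $x\in A$. Route $b^x$ inside $G_A$ at cost at most $1$. In addition, send $\mu_i\chi_i(x)\rho_i^+(z)$ units from $z$ to $t_i^+$, and $\mu_i\chi_i(x)\rho_i^-(z)$ units from $t_i^-$ to $z$. The resulting flow routes $a_x$. On a new edge, the ratio of flow to weight has absolute value $(\mu_i\rho_i^\pm(z)/\lambda)^{1/p}$. Hence
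$$\|a_x\|_{\widehat G_A}\le\left(\frac2\lambda+1\right)^{1/p}\le\left(\frac2\lambda\right)^{1/p}\left(1+\frac\lambda{2p}\right)=:U.$$
For $p=\infty$, this reads $U=1$.

\textbf{Expensive queries.} Let $y\notin A$. Let $\phi$ equal $\lambda\phi_y$ on $G_A$, and set $\phi(t_i^\pm):=\pm\chi_i(y)$. Then $\ip{a_y}\phi=2$.

To compute the energy, pick $i$ with probability $\mu_i$, a uniform sign $\pm$, and a vertex $z\sim\rho_i^\pm$. Let $\omega:=\pm\chi_i(y)\phi_y(z)$. By Lemma \ref{lem:shatter}, $\E\,\omega=1/2$ and $|\omega|\le d+1$. Since $r/p=r-1$ and $\lambda(d+1)\le1/2$,
\begin{align*}
\mc E_{\widehat G_A}(\phi)^r&\le2\lambda^{r-1}\,\E(1-\lambda\omega)^r+\lambda^r(1-\zeta)\\
&\le2\lambda^{r-1}\left(1-\frac{r\lambda}2+C\lambda^2(d+1)^2+\frac{\lambda(1-\zeta)}2\right)\\
&=2\lambda^{r-1}(1-u),\qquad\text{where }u:=\frac{\lambda(r-1)}2+\frac{\lambda\zeta}4.
\end{align*}
The energy is positive, so $u<1$. By (\ref{eq:dual}) and the inequality $(1-u)^{-1/r}\ge1+u/r$,
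$$\|a_y\|_{\widehat G_A}\ge\left(\frac2\lambda\right)^{1/p}(1-u)^{-1/r}\ge\left(\frac2\lambda\right)^{1/p}\left(1+\frac\lambda{2p}+\frac{\lambda\zeta}{4r}\right).$$
This is at least $(1+\beta)U$ for $\beta:=\lambda\zeta/(8r)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:terminal}]
For $n=2^t$, apply Proposition \ref{prop:terminals} to the fingerprint of Lemma \ref{lem:hamming}. Here $|X|=2^n$, $d=n+1$ and $2\zeta=\eta^t=n^{-O(1)}$. So $\beta\ge c_1n^{-C_1}$ for some constants $c_1,C_1>0$. Choose the largest such $n$ with $2n+2\le k$ and $c_1n^{-C_1}\ge2\ep$. Then $n=\Omega(\min\{k,\ep^{-1/C_1}\})$. Add terminals as pendant vertices until there are exactly $k$.

\textbf{Sketches.} Since $\ep<\beta$, a $(1+\ep)$-sketch of $\widehat G_A$ determines $A$. There are $2^{2^n}-1$ choices for $A$, so some sketch has $\Omega(2^n)$ bits.

\textbf{Sparsifiers.} Suppose that every $\widehat G_A$ has a sparsifier with at most $v$ vertices. Divide the resulting norm by $(1+\ep)U$ and restrict it to the span of the $a_x$, which has dimension at most $d$. This norm is $v^2$-representable. It is at most $1$ on $a_x$ for $x\in A$, and at least $(1+\beta)/(1+\beta/2)\ge1+\beta/3$ on $a_y$ for $y\notin A$. By Lemma \ref{lem:count}, $v\ge2^{n/6}$ once $n$ is large enough.
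\end{proof}

\section{Lower bound for subspace sketches}

In this section, we prove Theorem \ref{thm:sketch} using fingerprints with $\sigma$ close to $0$.

\begin{lemma}\label{lem:fold}
Let $p\ne2$. There is a $C\ge2$ such that for every $n\ge2$ and every power of two $q\ge2$, the set $\F_q^n$ has a $(d,\sigma)$-fingerprint with $d\le q^{C\ln n}$ and $\sigma\le(C\ln n)/q$.
\end{lemma}

\subsection{One round of shortening}

Let $r:=\max\{p,p'\}$, so that $r>2$. Fix an integer $t\ge2$ with $(t-1)(r-1)-t\ge r$, taking $t=2$ if $r=\infty$. Let $L$ be a uniformly random line through the origin of $\F_q^t$. The number of such lines is $s:=(q^t-1)/(q-1)$, and $q^{t-1}\le s\le q^t$.

For a matrix $\Delta\in\F_q^{t\times l}$, let $\pi_L\Delta$ be the result of reducing each column modulo $L$. This is a string of $(t-1)l$ field elements. The error made by testing $\pi_L\Delta=0$ in place of $\Delta=0$ is
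$$e_l(\Delta):=\Pr_L[\pi_L\Delta=0]-\delta(\Delta)=\begin{cases}1/s&\text{if $\Delta$ has rank one,}\\0&\text{otherwise.}\end{cases}$$

\begin{proposition}\label{prop:round}
$\gamma(e_l)\le9/q$ for every $l\ge1$.
\end{proposition}

\begin{proof}
\textbf{Square matrices.} There are $s(q^t-1)$ matrices of rank one in $\F_q^{t\times t}$. For finite $r$, the choice of $t$ gives
$$\|e_t\|_r^r\le q^ts^{1-r}\le q^{t-(t-1)(r-1)}\le q^{-r}.$$
For $r=\infty$, we have $\|e_t\|_\infty=1/s\le1/q$. In both cases, $\gamma(e_t)\le1/q$ by the ``Entries'' property.

\textbf{General matrices.} Let $W\in\F_q^{l\times t}$ be uniform, and put $\bar e(\Delta):=\E_W\,e_t(\Delta W)$. By Fact \ref{fact:gamma}, $\gamma(\bar e)\le1/q$. It remains to show that $\gamma(e_l-\bar e)\le8/q$.

Let $\psi:\F_q\to\{\pm1\}$ be a nontrivial additive character, and write $\ip C\Delta:=\sum_{i,j}C_{ij}\Delta_{ij}$. Fix a subspace $V\subset\F_q^t$ that is either $\{0\}$ or a line. Let $C\in\F_q^{t\times l}$ and $B\in\F_q^{t\times t}$ have independent uniform columns in $V^\perp$. By orthogonality of characters,
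\begin{align*}
\mathbf 1[\text{all columns of $\Delta$ lie in $V$}]&=\E_C\,\psi(\ip C\Delta),\\
\Pr_W[\text{all columns of $\Delta W$ lie in $V$}]&=\E_{B,W}\,\psi(\ip{BW^T}\Delta).
\end{align*}
The columns of $B$ span $V^\perp$ except with probability at most $\sum_{i\ge1}q^{-i}\le2/q$. Conditioned on any such $B$, the matrix $BW^T$ has the same law as $C$. So the laws of $C$ and $BW^T$ are at $\ell_1$ distance at most $4/q$. By the ``Characters'' property, the two displayed functions of $\Delta$ differ by at most $4/q$ in the norm $\gamma$. Applying this to $V=\{0\}$, and to $V=L$ on average over $L$, proves the claim.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:fold}]
We recursively define a convex combination $\Phi_n$ of characters of $\F_q^n$. If $n\le2t^2$, let $\Phi_n:=\delta$, the average of all $q^n$ characters. Otherwise, let $l:=\lceil n/t\rceil$, and regard $\Delta\in\F_q^n$ as a $t\times l$ matrix by padding it with zeros. Set
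$$\Phi_n(\Delta):=\E_L\,\Phi_{n'}(\pi_L\Delta),\qquad\text{where }n':=(t-1)l\le n-\frac nt+t\le\left(1-\frac1{2t}\right)n.$$
The recursion has at most $2t\ln n$ rounds.

\textbf{Length.} Each round multiplies the number of characters by at most $s\le q^t$. So $\Phi_n$ uses at most $q^{2t^2(1+\ln n)}$ of them.

\textbf{Error.} We have $\Phi_n-\delta=\E_L[(\Phi_{n'}-\delta)\circ\pi_L]+e_l$ on $\F_q^n$. By Fact \ref{fact:gamma} and Proposition \ref{prop:round}, each round adds at most $9/q$. So $\gamma(\Phi_n-\delta)\le18t(\ln n)/q$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:sketch}}

\begin{proof}[Proof of Theorem \ref{thm:sketch}]
Let $C$ be the constant of Lemma \ref{lem:fold}, and let $q$ be the least power of two that is at least $4CK\ln d$. Put
$$u:=\frac{\ln d}{C\ln q}=\Omega\left(\frac{\log d}{\log(K\log d)}\right)\qquad\text{and}\qquad n:=\lfloor e^u\rfloor\le d.$$
Since $K\le d^c$, we can make $u$ exceed any prescribed constant by taking $c$ small and $d$ large. Lemma \ref{lem:fold} then gives a $(d,1/(4K))$-fingerprint on $X:=\F_q^n$. For such $c$ and $d$, we also have $n/(Cu)\ge10e^{u/2}\ge10D$. Therefore
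$$|X|=q^n=d^{n/(Cu)}\ge d^{10D}.$$

Apply Lemma \ref{lem:shatter} with $\sigma'=1/(2K)$, and let $\mc S_A$ be the span of $b_1,\dots,b_d$ in $G_A$. The query $a_x:=(\mu_i\chi_i(x))_i\in\R^d$ does not depend on $A$. Its cost is at most $1$ if $x\in A$, and at least $2K$ otherwise.

\textbf{Sketches.} A $K$-sketch determines $A$, so some sketch has $\Omega(|X|)$ bits. This exceeds $d^D$.

\textbf{Dimension.} Suppose that every $\mc S_A$ embeds with distortion $K$ into a quotient of $\ell_p^m$ for some $m<d^D$. After padding to a common $m$ and dividing by $K$, these embeddings give seminorms that satisfy the hypothesis of Lemma \ref{lem:count} with $\beta=1$. Hence $|X|\le O(d^{3D})$, which is false for large $d$.
\end{proof}

\section{Sharper bounds for graph sparsifiers}

In this section, we prove Theorem \ref{thm:graph}, so we assume that $1<p<\infty$. For a surjective linear map $Q:\R^M\to\R^d$, write $\|a\|_Q:=\min\{\|f\|_p:Qf=a\}$. Large graphs realize all of these norms.

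\begin{proposition}\label{prop:quotient}
For every such $Q$, there is a graph $G$ with demands $b_1,\dots,b_d$ such that $\frac12\|a\|_Q\le\|\sum_ia_ib_i\|_G\le2\|a\|_Q$ for all $a\in\R^d$.
\end{proposition}

\begin{proof}
Apply Lemma \ref{lem:realize} with the $v_i$ the standard basis of $\R^d$ and the $h_j$ the columns of $Q$. Choose $\kappa$ so small that $\kappa(\|Qf\|_1+\|f\|_1)\le\|f\|_p$ for all $f$, and $\kappa\|\xi\|_1\le\|Q^T\xi\|_{p'}$ for all $\xi$. The upper bound follows from ``Flows.'' The lower bound follows from ``Potentials,'' ``Drops'' and (\ref{eq:dual}), because $\xi\mapsto\|Q^T\xi\|_{p'}$ is the dual norm of $\|\cdot\|_Q$.
\end{proof}

\subsection{Small graphs are close to subspaces of $\ell_p$}

The next proposition is a weighted form of the oblivious routing theorem of Englert and R\"acke \cite{ER09}. We include its short derivation from the following result.

\begin{theorem}[\cite{FRT04}, with Steiner points removed by \cite{Gup01}]\label{thm:frt}
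Consider a metric $\mathrm{dist}$ on $n\ge2$ points and nonnegative weights $c_{uv}$ on pairs of points. There is a tree $\mc T$ on the same points, with edge lengths given by $\mathrm{dist}$, such that $\sum c_{uv}\,\mathrm{dist}_{\mc T}(u,v)\le O(\log n)\sum c_{uv}\,\mathrm{dist}(u,v)$.
\end{theorem}

\begin{proposition}\label{prop:oblivious}
For every graph $H$ with $n\ge2$ vertices, there is a linear map $R$ from demands to $\R^{E(H)}$ with $\|b\|_H\le\|Rb\|_p\le O(\log n)\|b\|_H$ for all $b$.
\end{proposition}

\begin{proof}
Consider the finitely many trees $\mc T$ on $V(H)$ in which each tree edge is labeled with a path of $H$ between its endpoints. Let $F_{\mc T}b$ be the flow obtained by routing $b$ in $\mc T$ and following the labels. Let $b_e$ be the unit demand across $e$, let $W$ be the diagonal matrix of weights, and put
$$M_{\mc T}(e',e):=|(F_{\mc T}b_e)_{e'}|\,w_e/w_{e'}.$$
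If $f$ routes $b$, then $|W^{-1}F_{\mc T}b|\le M_{\mc T}|W^{-1}f|$ entrywise.

Given positive vectors $x,y\in\R^{E(H)}$, assign $e$ the length $x_e/w_e$, and assign its pair of endpoints the weight $y_ew_e$. Theorem \ref{thm:frt}, with shortest paths as labels, gives a tree with $x^TM_{\mc T}y\le O(\log n)\ip xy$. By continuity, this extends to nonnegative $x$ and $y$.

Write $x_e=u_e^{1/p'}$ and $y_e=v_e^{1/p}$ for probability vectors $u$ and $v$. Then $\ip xy\le1$, and $x^TM_{\mc T}y$ is jointly concave in $(u,v)$. By the minimax theorem, there is a distribution on trees for which the nonnegative matrix $\E M_{\mc T}$ has $\ell_p$ operator norm $O(\log n)$. Take $R:=W^{-1}\E F_{\mc T}$. The lower bound on $\|Rb\|_p$ holds because $\E F_{\mc T}b$ routes $b$.
\end{proof}

\subsection{Quotients that are far from subspaces of $\ell_p$}

The examples below are classical; see \cite{FJ80} for the kind used when $p<2$, and \cite{FJS88} for $p>2$. We verify the bounds directly, using Khintchine's inequality and three standard results.
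\begin{itemize}
\item (Kashin \cite{Kas77}) Some $d$-dimensional subspace $E\subset\R^{2d}$ has $\|z\|_2\le O(d^{-1/2})\|z\|_1$ for all $z\in E$. Hence $\|z\|_2=\Theta(d^{1/2-1/p})\|z\|_p$ on $E$ when $p\le2$.
\item (Stable embeddings, see \cite{JS82}) If $1\le p'<s'<2$, then $\ell_{s'}^d$ embeds into some $\ell_{p'}^M$ with distortion $2$.
\item (Rosenthal \cite{Ros70}) For $p>2$ and independent mean-zero random variables $Z_i$, we have $\E|\sum Z_i|^p\le O\big(\sum\E|Z_i|^p+(\sum\E Z_i^2)^{p/2}\big)$.
\end{itemize}

\begin{proposition}\label{prop:far}
Let $p\ne2$ and let $\alpha$ be as in Theorem \ref{thm:graph}. For every $d$, there is a $Q$ such that every linear embedding of $(\R^d,\|\cdot\|_Q)$ into any $\ell_p^m$ has distortion $\Omega(d^\alpha)$.
\end{proposition}

\begin{proof}
In each case, let $R$ be a noncontracting embedding of norm $K$, with rows $z_1,\dots,z_m$. Let $\varsigma$ be a uniformly random sign vector.

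\textbf{The case $p<2$.} Let $Q$ be the orthogonal projection of $\R^{2d}$ onto Kashin's subspace $E\cong\R^d$, and regard the rows $z_l$ as vectors in $E$. Each standard basis vector $e_j$ has $\|Qe_j\|_Q\le1$, so $\sum_l\|z_l\|_p^p=\sum_j\|RQe_j\|_p^p\le2dK^p$. Therefore
$$\E\|Q\varsigma\|_Q^p\le\sum_l\E|\ip{z_l}\varsigma|^p\le\sum_l\|z_l\|_2^p\le O(d^{1-\alpha p}K^p).$$
The rows of $Q$ have Euclidean norm at most $1$, so Khintchine's inequality gives $\E\|Q\varsigma\|_{p'}^{p'}=O(d)$. If $Qf=Q\varsigma$, then $\ip\varsigma{Q\varsigma}=\ip f{Q\varsigma}$. Two applications of H\"older's inequality now give
$$d=\E\ip\varsigma{Q\varsigma}\le\E\big[\|Q\varsigma\|_Q\|Q\varsigma\|_{p'}\big]\le O(d^{1/p-\alpha}K)\cdot O(d^{1/p'})=O(d^{1-\alpha}K).$$

\textbf{The case $p>2$.} Let $1/s:=1/4+1/(2p)$, so that $2<s<p$. The dual of the stable embedding shows that the norm of $\ell_s^d$ is within a factor of $2$ of some $\|\cdot\|_Q$. We may therefore assume that $R$ embeds $\ell_s^d$. Then
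$$\sum_l\|z_l\|_p^p=\sum_i\|Re_i\|_p^p\le K^pd\qquad\text{and}\qquad\sum_l\|z_l\|_2^p\le\E\|R\varsigma\|_p^p\le K^pd^{p/s}.$$
Obtain $y$ from $\varsigma$ by keeping each coordinate independently with probability $d^{-1/2}$ and setting the rest to zero. By the inequalities of Jensen and Rosenthal,
$$d^{p/(2s)}\le\E\|y\|_s^p\le\E\|Ry\|_p^p\le O\left(d^{-1/2}K^pd+d^{-p/4}K^pd^{p/s}\right)=O(K^pd^{1/2}).$$
Hence $K=\Omega(d^{1/(2s)-1/(2p)})=\Omega(d^\alpha)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:graph}]
\textbf{Lower bound.} Realize the norm of Proposition \ref{prop:far} using Proposition \ref{prop:quotient}, and let $\mc S$ be the span of the $b_i$. Suppose that $H$ is an $(\mc S,K)$-sparsifier with $n$ vertices. By Proposition \ref{prop:oblivious}, the norm embeds into $\ell_p^{E(H)}$ with distortion $O(K\log n)$. So $\log n=\Omega(d^\alpha/K)$.

\textbf{Upper bound.} Let $1<p<2$. A quotient of $\ell_p$ has type $p$. It also has cotype $2$, because its dual is a subspace of $\ell_{p'}$, which has type $2$. Both properties pass to the subspace $(\mc S,\|\cdot\|_G)$, with constants depending only on $p$. A $d$-dimensional space with bounded type $p$ and cotype $2$ constants is within distortion $O(d^{1/p-1/2})$ of $\ell_2^d$ \cite{KRT80}. By Kashin's theorem, $\ell_2^d$ embeds into $\ell_p^{2d}$ with constant distortion. Finally, in a star with $2d$ edges of weight $1$, the cost of a demand is the $\ell_p$ norm of its values on the leaves. This star is the required sparsifier.
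\end{proof}

\appendix

\section{Counting representable seminorms}\label{app:count}

\begin{proof}[Proof of Lemma \ref{lem:count}]
Every finite spanning family in a vector space contains a basis in which all members of the family have coefficients in $[-1,1]$. Indeed, choose a basis of maximum volume and apply Cramer's rule. We use this twice.

\textbf{Queries.} Choose $X_0\subseteq X$ with $|X_0|\le d$ such that $a_x=\sum_{i\in X_0}c_{xi}a_i$, with $|c_{xi}|\le1$, for all $x\in X$. Consider only the proper subsets $A$ that contain $X_0$. There are at least $2^{|X|-d}-1$ of them. Fix one, and let $L$ and $Z$ represent its seminorm. For each $i\in X_0$, pick $u_i\in La_i+Z$ with $\|u_i\|_p\le1$.

\textbf{Subspace.} Apply the same fact to the $m$ coordinate functionals restricted to $Z$, and pass to the dual basis. This gives a basis $z_1,\dots,z_s$ of $Z$ with entries in $[-1,1]$, in which the coefficients of any $z\in Z$ are $s$ of its coordinates. The vector $\sum_ic_{xi}u_i$ has norm at most $d$, so a point of $Z$ nearest to it has norm at most $2d$. The value of the seminorm on $a_x$ is therefore
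$$\min_{t\in[-2d,2d]^s}\Big\|\sum_{i\in X_0}c_{xi}u_i-\sum_{j=1}^st_jz_j\Big\|_p.$$

\textbf{Rounding.} Let $\tau:=\beta/(6dm^2)$. Suppose that two sets $A$ and $A'$ have the same $s$, and that their vectors $u_i$ and $z_j$ agree entrywise within $\tau$. Then their values on each $a_x$ differ by at most $m\tau(d+2dm)\le\beta/2$, so $A=A'$. There are at most $m(m+d)$ entries, all in $[-1,1]$. Hence
$$2^{|X|-d}-1\le(m+1)\lceil2/\tau\rceil^{m(m+d)},$$
and taking logarithms proves the lemma.
\end{proof}

\end{document}
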